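\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\pr}{pr}

\title{The optimal order of growth in Flenner's restriction theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
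We study how large the degree of a general hypersurface must be for a slope semistable sheaf to stay semistable on it. For a pure sheaf of dimension $n\geq 2$ and multiplicity less than $\binom{s+n-1}{n-1}$ on complex projective space, we prove that every degree $a\geq 64s$ suffices. Explicit stable bundles show that this is optimal up to the factor $64$. For sheaves of rank $r$ on a fixed normal variety, it lowers the bound in Flenner's theorem from order $r^{2/(n-1)}$ to order $r^{1/(n-1)}$.
\end{abstract}

\maketitle

\section{Introduction}

Many statements about a semistable sheaf $E$ on a projective variety $X$ are proved by restricting $E$ to a hypersurface and inducting on the dimension. The restriction has to stay semistable for this to work, and a hyperplane will not always do: the tangent bundle of $\PP^n$ is stable, but is unstable on every hyperplane. Mehta and Ramanathan \cite{MR} showed that a general hypersurface of large enough degree always works. Bogomolov and Langer gave effective bounds involving the discriminant of $E$ (see \cite[Chapter 7]{HL} and \cite{La04}), and Pavel \cite{Pa} extended Langer's method to pure sheaves.

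In characteristic zero, the degree can be bounded without any reference to Chern classes. Suppose $X$ has dimension $n$ and $E$ is torsion free of rank $r$. Maruyama \cite{Ma} proved that a general hyperplane works when $X$ is smooth and $r<n$. In 1984, Flenner \cite{Fl} proved that for normal $X$ a general hypersurface of degree $a$ works as soon as
\begin{equation}\label{eq:flenner}
\frac{\binom{a+n}{n}-a-1}{a}>\deg(X)\cdot\max\left\{\frac{r^2-1}{4},\,1\right\}.
\end{equation}
This requires $a$ to grow like $r^{2/(n-1)}$, which is quadratic growth on a surface. Further results of this type appear in \cite{La10} and, for stability, in the work of Balaji and Koll\'ar \cite{BK}, who raise the problem of finding the optimal bounds in restriction theorems. To our knowledge, the exponent in \eqref{eq:flenner} has not been lowered, and the following question has remained open even on $\PP^2$.

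\begin{question}\label{q:main}
How fast must $a$ grow with $r$ for every semistable sheaf of rank $r$ to remain semistable on a general hypersurface of degree $a$?
\end{question}

We answer Question \ref{q:main} on $\PP^n$ up to an absolute constant factor. Our upper bound holds for all pure sheaves, with the multiplicity in place of the rank. Let $s(n,\rho)$ be the least integer $s\geq 1$ such that
\[
\rho<\binom{s+n-1}{n-1}.
\]

\begin{theorem}\label{thm:main}
Let $E$ be a slope semistable pure sheaf on $\PP^m_\CC$ of dimension $n\geq 2$ and multiplicity at most $\rho$. If $a\geq 64\,s(n,\rho)$, then the restriction of $E$ to a general hypersurface of degree $a$ is slope semistable.
\end{theorem}

A sheaf of rank $r$ on $X$ has multiplicity $r\deg X$, and $\binom{s+n-1}{n-1}>s^{n-1}/(n-1)!$. So in Flenner's setting we get:

\begin{corollary}\label{cor:normal}
Let $X\subset\PP^m_\CC$ be a normal variety of dimension $n\geq 2$, and let $E$ be a slope semistable torsion free sheaf of rank $r$ on $X$. Then $E$ is slope semistable on the intersection of $X$ with a general hypersurface of any degree
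\[
a\geq 64\left\lceil\big((n-1)!\;r\deg X\big)^{1/(n-1)}\right\rceil .
\]
\end{corollary}

On a surface, the condition is $a\geq 64\,r\deg X$. In the other direction, we prove:

\begin{theorem}\label{thm:sharp}
For all $n\geq 2$ and $b\geq 1$, there is a slope stable vector bundle of rank $\binom{b+n-1}{n-1}$ on $\PP^n$ whose restriction to a general hypersurface of degree $b$ is not semistable.
\end{theorem}

Let $a(n,\rho)\geq1$ be the least degree from which the conclusion of Theorem \ref{thm:main} always holds. Taking $b=s(n,\rho)-1$ when this is positive, we find
\[
s(n,\rho)\leq a(n,\rho)\leq 64\,s(n,\rho)\qquad\text{for all } n\geq 2,\ \rho\geq 1.
\]
The same bounds hold if one only allows vector bundles of rank at most $\rho$ on $\PP^n$.

We do not know whether $a(n,\rho)=s(n,\rho)$. Because of the constant, \eqref{eq:flenner} remains the better bound in small rank. Flenner's theorem also covers complete intersections of higher codimension, which we do not treat.

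\subsection{Methods}
Flenner's proof refines that of the Grauert--M\"ulich theorem \cite{OSS}. It bounds the gaps between the Harder--Narasimhan slopes of the restriction, and concludes because a nonzero gap is at least about $4/r^2$. This is where the square comes from, so we argue without any lower bound on the gaps.

We first degenerate the sheaf to one that is fixed by a Borel subgroup, as Hartshorne \cite{Ha} did for subschemes. As in \cite{MR}, we also degenerate the hypersurface, in our case to a multiple hyperplane. The highest root vector acts on a fiber of the Borel-fixed sheaf by a nilpotent operator $N$. A finite-dimensional relative of Bernstein's inequality for the Weyl algebra shows that $N^{2s}=0$ when the multiplicity is less than $\binom{s+n-1}{n-1}$.

A subsheaf on the multiple hyperplane defines an elementary transformation of the sheaf. In the spirit of Grauert--M\"ulich, we take its Harder--Narasimhan filtration along a family of lines, and obtain subsheaves on the ambient space. Semistability then gives the bound we want, up to a local term. Controlling this term when $a$ is large compared with the nilpotency order of $N$ is the main step, and is done in Section \ref{sec:line}.

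\section{Preliminaries}

\subsection{Notation and conventions}
The ground field is $\CC$, and $x^+=\max\{x,0\}$. We write the Hilbert polynomial of a coherent sheaf $E$ on $\PP^m$ as $\sum_i\alpha_i(E)k^i/i!$. If $E$ has dimension $n$, its \emph{multiplicity} is $\alpha_n(E)$ and its \emph{slope} is $\hat\mu(E)=\alpha_{n-1}(E)/\alpha_n(E)$. A pure sheaf is \emph{semistable} if no subsheaf has larger slope. For torsion free sheaves on a normal variety, this is the usual notion defined by $\mu=\deg/\rk$. We always assume $n\geq2$.

\subsection{Good forms}
Let $E$ be pure of dimension $n$, and let $f$ be a form of degree $a$ that is a nonzerodivisor on $E$. Then $E/fE$ has slope $\hat\mu(E)-a/2$.

\begin{definition}
Such an $f$ is \emph{good} for $E$ if every quotient $Q$ of $E/fE$ satisfies
\begin{equation}\label{eq:good}
\alpha_{n-2}(Q)\geq(\hat\mu(E)-a/2)\,\alpha_{n-1}(Q).
\end{equation}
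We call $E$ \emph{$a$-bad} if it has no good form of degree $a$.
\end{definition}

\begin{lemma}\label{lem:good}
\leavevmode
\begin{enumerate}
\item If $E$ is not $a$-bad, then its restriction to a general hypersurface of degree $a$ is semistable.
\item In a flat family of pure $n$-dimensional sheaves over a base of finite type, the $a$-bad fibers form a closed set.
\item An extension of two sheaves of the same slope, neither of which is $a$-bad, is not $a$-bad.
\end{enumerate}
\end{lemma}

\begin{proof}
In a flat family, the pairs $(E,f)$ with $f$ a nonzerodivisor form an open set, over which $E/fE$ is flat. A quotient violating \eqref{eq:good} may be taken pure of dimension $n-1$. By Grothendieck's lemma \cite[Lemma 1.7.9]{HL}, such quotients have finitely many Hilbert polynomials. Since Quot schemes are proper, the good pairs form an open set, and (2) follows.

In particular, if one form is good for $E$ then a general form is good. For general $f$ the sheaf $E/fE$ is pure \cite[Corollary 1.1.14]{HL}, which gives (1). For (3), a general $f$ is good for both sheaves, the extension stays exact modulo $f$, and \eqref{eq:good} is additive.
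\end{proof}

\subsection{Borel-fixed sheaves}\label{sec:borel}
Choose coordinates $y_1,\dots,y_{m-n},x_0,\dots,x_n$ on $\PP^m$. Let $B\subset\GL_{m+1}$ be the Borel subgroup preserving the span of each initial segment of this list. By a \emph{Borel-fixed sheaf} we mean a semistable pure sheaf $E$ of dimension $n$ with a $B$-linearization.

The support of such a sheaf is $B$-stable, so it is the linear space $\PP^n=\{y=0\}$. Let $\cG$ be the pushforward of $E$ under the projection $[y:x]\mapsto[x]$. It is torsion free on $\PP^n$, of rank equal to the multiplicity of $E$. The subsheaves of $E$ are the subsheaves of $\cG$ preserved by all the maps $y_k\colon\cG\to\cG(1)$. We call these \emph{submodules}. Every nonzero submodule has slope at most $\mu:=\mu(\cG)$.

The sheaf $\cG$ is equivariant for the subgroup $B'\subset B$ that acts only on the variables $x_i$. Its singular locus is $B'$-stable of codimension at least $2$. Therefore
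\begin{equation}\label{eq:locfree}
\cG\text{ is locally free outside }\{x_0=x_1=0\}.
\end{equation}

On the chart $x_0\neq 0$, use coordinates $z_i=x_i/x_0$. The group $B'$ contains all translations of this chart, so there $\cG=U\otimes\OO$, where $U$ is the space of translation-invariant sections. The translations form a normal subgroup, so $B'$ acts on $U$. In particular, the one-parameter group
\begin{equation}\label{eq:shear}
x_n\longmapsto x_n+\beta x_1\qquad(\beta\in\CC)
\end{equation}
acts on $U$ by $\exp(\beta N)$, for a nilpotent operator $N$. It carries the fiber of $\cG$ at $(z_1,\dots,z_n)$ to the fiber at $(z_1,\dots,z_n+\beta z_1)$ by $\exp(\beta N)$. The functions $y_k/x_0$ are invariant under the translations and under \eqref{eq:shear}, so they act on $U$ by operators commuting with $N$.

\section{Reduction to Borel-fixed sheaves}

This section reduces Theorem \ref{thm:main} to a statement about $N$, by means of the following two propositions.

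\begin{proposition}\label{prop:reduction}
If some semistable pure sheaf of dimension $n$ and multiplicity at most $\rho$ is $a$-bad, then some Borel-fixed sheaf of dimension $n$ and multiplicity at most $\rho$ is $a$-bad.
\end{proposition}

\begin{proposition}\label{prop:nilpotent}
If a Borel-fixed sheaf has multiplicity less than $\binom{s+n-1}{n-1}$, then $N^{2s}=0$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:reduction}]
A semistable sheaf has a filtration whose quotients are slope stable of the same slope. By Lemma \ref{lem:good}(3), we may therefore assume that our $a$-bad sheaf is slope stable, hence Gieseker stable.

Let $\mathcal M$ be Simpson's moduli space of Gieseker semistable sheaves on $\PP^m$ with its Hilbert polynomial \cite{Si}, \cite[Section 4.3]{HL}. It is projective. It is a good quotient of an open subset of a Quot scheme, and the closed orbits there are those of the polystable sheaves.

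By Lemma \ref{lem:good}(2), the $a$-bad sheaves form a closed invariant subset upstairs. Its image in $\mathcal M$ is closed, nonempty and $\GL_{m+1}$-stable, so it contains a $B$-fixed point by Borel's theorem. The polystable sheaf over this point is $a$-bad, since its orbit lies in the closure of every orbit in the fiber. By Lemma \ref{lem:good}(3), one of its stable summands $E$ is $a$-bad. The connected group $B$ permutes the finitely many isomorphism classes of summands, so $g^*E\cong E$ for all $g\in B$.

It remains to linearize $E$. The pairs $(g,\ g^*E\xrightarrow{\sim}E)$ form a linear algebraic group $\widetilde B$, which is an extension of $B$ by $\operatorname{Aut}(E)=\CC^\times$. The unipotent radical of $\widetilde B$ maps isomorphically to that of $B$. The induced surjection of maximal tori has connected kernel, so it splits. Hence $\widetilde B\to B$ has a section.
\end{proof}

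Proposition \ref{prop:nilpotent} follows from a lemma on the Heisenberg algebra.

\begin{lemma}\label{lem:heisenberg}
Let $U$ be a finite-dimensional $\mathbb Z^k$-graded vector space. Let $N$ be a nilpotent operator of degree $0$. For $1\leq i\leq k$, let $X_i$ and $Y_i$ be operators of degrees $\epsilon_i$ and $-\epsilon_i$, where $\epsilon_i$ is the $i$th basis vector. Assume they commute with $N$ and satisfy $[Y_i,X_i]=N$. If $s\geq 0$ and $N^{2s}\neq0$, then $\dim U\geq\binom{s+k+1}{k+1}$.
\end{lemma}

\begin{proof}
We induct on $k$. For $k=0$ we have $\dim U\geq 2s+1$. For $k\geq1$, write $U=\bigoplus U_d$ according to the last grading, shifted so that $N^{2s}\neq0$ on $U_0$. Put $X=X_k$, $Y=Y_k$ and $h=XY$. Then
\[
Y^dX^d=(h+N)(h+2N)\cdots(h+dN),\qquad X^dY^d=h(h-N)\cdots(h-(d-1)N).
\]
These are coprime binary forms of degree $d$ in the commuting operators $h$ and $N$. So $N^{2d}$ lies in the ideal they generate in $\CC[h,N]$.

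Suppose $1\leq d\leq s$ and $N^{2s-2d}$ kills both $U_d$ and $U_{-d}$. Then $N^{2s-2d}Y^dX^d$ and $N^{2s-2d}X^dY^d$ both kill $U_0$, and hence so does $N^{2s}$, a contradiction. Thus for each $0\leq d\leq s$, the operator $N^{2(s-d)}$ is nonzero on $U_d$ or on $U_{-d}$. By induction,
\[
\dim U\geq\sum_{d=0}^s\binom{s-d+k}{k}=\binom{s+k+1}{k+1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nilpotent}]
For $1<i<n$, the one-parameter groups $x_i\mapsto x_i+\beta x_1$ and $x_n\mapsto x_n+\beta x_i$ lie in $B'$. Their generators act on $U$, commute with $N$, and have commutator $\pm N$. Grade $U$ by the torus that scales $x_2,\dots,x_{n-1}$. After adjusting signs, Lemma \ref{lem:heisenberg} applies with $k=n-2$.
\end{proof}

\section{An inequality on the line}\label{sec:line}

Here we prove the estimate behind the main theorem. Fix a finite-dimensional vector space $U$, an operator $N$ on $U$ with $N^{\kappa+1}=0$ for some $\kappa\geq1$, an integer $a\geq 1$, and $w\in\CC^\times$. Put
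\[
K=\CC(t),\qquad R=\CC[t]_{(t)},\qquad \beta=\frac{v-w}{t},
\]
so that $K[\beta]=K[v]$. A subscript $K$ denotes extension of scalars from $\CC$. Stating the estimate takes some notation.

\subsection{Two extensions to $\PP^1$}
Extend $U[v]$ to a bundle on $\PP^1$ by taking $U[[1/v]]$ as the formal sections at infinity. Extend $U_K[v]$ to a bundle on $\PP^1_K$ by taking $\exp(\beta N)U_K[[1/v]]$ instead. The second extension does not depend on $w$. It is also trivial, via $\sigma\mapsto\exp(\beta N)\sigma$.

Every torsion free subquotient $W$ of $U[v]$ inherits two extensions, a bundle $W^0$ on $\PP^1$ and a bundle $W^N$ on $\PP^1_K$. Both constructions preserve exact sequences, and the second also applies to subquotients of $U_K[v]$.

The \emph{indices} of a bundle $\bigoplus\OO(-d_i)$ are the integers $d_i$. Since $\exp(\pm\beta N)$ has a pole of order at most $\kappa$ at infinity, we have $W^0_K(-\kappa)\subset W^N\subset W^0_K(\kappa)$. Hence
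\begin{equation}\label{eq:indices}
\text{the indices of $W^0$ and $W^N$, listed in increasing order, differ by at most $\kappa$.}
\end{equation}

Call a $\CC[v]$-submodule $M\subset U[v]$ \emph{of level $a$} if it contains $v^aU[v]$, and put $c(M)=\dim M/v^aU[v]$. The indices of $M^0$ lie in $[0,a]$ and satisfy $\sum(a-d_i)=c(M)$. The same holds for $M^N$.

Given $M$ and a saturated submodule $S\subset U[v]$, define
\[
q(S)=\dim\frac{S+M}{M},\qquad q^\vee(S)=\dim\frac{S+M}{S+v^aU[v]}.
\]
We use the same notation over $K$. The function $q$ increases with $S$, the function $q^\vee$ decreases, and
\begin{equation}\label{eq:qq}
q(S)-q^\vee(S)=a\rk S-c(M).
\end{equation}

For $0\leq j<a$, let $T_j\subset M_K$ be the submodule given by the sum of the summands of $M^N$ of index at most $j$. Let $n_j$ be its rank, let $S_j$ be its saturation in $U_K[v]$, and put $q_j=q(S_j)=\dim_K S_j/T_j$. Note that $\sum_{j<a}n_j=c(M)$.

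\subsection{Three lattices}
In the $K$-vector space $V=U_K[v]/v^aU_K[v]$, consider the $R$-lattices
\[
L=\bigoplus_{j<a}Rv^j\otimes U,\qquad L_0=\bigoplus_{j<a}R\beta^j\otimes U,\qquad L_N=\exp(\beta N)L_0 .
\]
For two lattices $\Lambda,\Lambda'$ in the same space, let $[\Lambda:\Lambda']$ be the length of $\Lambda/(\Lambda\cap\Lambda')$ minus the length of $\Lambda'/(\Lambda\cap\Lambda')$. For $M$ of level $a$, let $\overline M\subset V$ be the image of $M_K$, and define
\[
\iota_0(M)=[\overline M\cap L_0:\overline M\cap L],\qquad \iota_N(M)=[\overline M\cap L_N:\overline M\cap L].
\]

\begin{proposition}\label{prop:line}
If $a\geq32\kappa$, then every submodule $M$ of level $a$ satisfies
\[
\iota_N(M)+\sum_{j=0}^{a-1}q_j\ \geq\ \frac{a-1}{2}\,c(M).
\]
\end{proposition}

The plan is to compute $\iota_0$ exactly, to bound $\iota_N$ directly for modules of the form $S+v^aU[v]$, and to compare a general $M$ with a nearby module of that form.

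\begin{lemma}\label{lem:untwisted}
If $M^0$ has indices $d_i$, then $\iota_0(M)+\frac12c(M)=\frac12\sum_i(a-d_i)^2$.
\end{lemma}

\begin{proof}
Identify $M/v^aU[v]$ with the space of elements of $M$ of degree less than $a$. Choose a basis adapted to the filtration by order of vanishing at $v=w$. It is an $R$-basis of $\overline M\cap L$. Dividing each element of order $j$ by $t^j$ gives an $R$-basis of $\overline M\cap L_0$. So $\iota_0(M)$ is the sum of these orders.

Since $v-w$ is a unit modulo $v^a$, we have $(v-w)^j\sigma\in M$ if and only if $\sigma\in M$. The elements of order at least $j$ therefore form a space of dimension $h^0(M^0(a-1-j))=\sum_i(a-d_i-j)^+$. Summing over $j\geq1$ gives $\iota_0(M)=\sum_i\binom{a-d_i}{2}$.
\end{proof}

For the next two lemmas, put $u=1/\beta=t/(v-w)$, and let $A=R[u]\subset K[v]/(v^a)$. The element $\eta=uv=t+wu$ satisfies $\eta^a=0$. Thus $A$ is a local ring with maximal ideal $(t,u)$, and both $(\eta^j)_{j<a}$ and $(u^j)_{j<a}$ are $R$-bases of $A$. In particular,
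\begin{equation}\label{eq:A}
L_0=\beta^{a-1}A\otimes U,\qquad [A:R[v]/(v^a)]=-\binom a2 .
\end{equation}
On a $K[v]/(v^a)$-module of dimension $d$, the determinant of $u$ is $(-t/w)^d$.

\begin{lemma}\label{lem:lipschitz}
If $M_1\subset M_2$ are of level $a$, then
\[
\big|(\iota_N-\iota_0)(M_2)-(\iota_N-\iota_0)(M_1)\big|\leq\kappa\dim M_2/M_1 .
\]
\end{lemma}

\begin{proof}
The left side is $|[\Lambda_N:\Lambda_0]|$, where $\Lambda_N$ and $\Lambda_0$ are the images of $\overline M_2\cap L_N$ and $\overline M_2\cap L_0$ in $\overline M_2/\overline M_1$. The matrices $u^\kappa\exp(\pm\beta N)$ have entries in $A$, so $u^\kappa L_0\subset L_N\subset u^{-\kappa}L_0$ by \eqref{eq:A}. The spaces $\overline M_i$ are stable under $u^{\pm1}$. Hence $u^\kappa\Lambda_0\subset\Lambda_N\subset u^{-\kappa}\Lambda_0$, and we conclude by taking determinants.
\end{proof}

\begin{lemma}\label{lem:free}
If $S\subset U[v]$ is saturated of rank $p$, then
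\[
\iota_N(S+v^aU[v])\geq p\binom a2+a\deg S^N .
\]
\end{lemma}

\begin{proof}
Let $\sigma_1,\dots,\sigma_p$ be a basis of $S$, and put $k=-\deg S^N$. Substitute $v=w+t\beta$ and consider
\[
\omega=\bigwedge_i\exp(-\beta N)\sigma_i\ \in\ \Big(\bigwedge\nolimits^pU\Big)[t,\beta].
\]
Since $S$ is saturated, $\omega$ vanishes nowhere on the $(t,\beta)$-plane, and its degree in $\beta$ is $k$. So the coordinates of $u^k\omega$ are polynomials in $t$ and $u$ with no common factor.

Let $P=\CC[t,u]_{(t,u)}$. Intersect $U\otimes P$ with the span of the vectors $\exp(-\beta N)\sigma_i$ over $\CC(t,u)$. The result is a reflexive module over a regular local ring of dimension two, so it has a basis $\tau_1,\dots,\tau_p$. It is saturated in $U\otimes P$, so the coordinates of $\bigwedge\tau_i$ have no common factor. Thus $\bigwedge\tau_i$ is a unit of $P$ times $u^k\omega$.

Because $S$ is a direct summand of $U[v]$, we can write $\exp(\beta N)\tau_i=\sum_jC_{ij}\sigma_j$ with $C_{ij}\in P[1/u]$. Then $\det C$ is a unit of $P$ times $u^k$.

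Now apply the natural maps $P\to A$ and $P[1/u]\to K[v]/(v^a)$, and write $M=S+v^aU[v]$. By \eqref{eq:A}, the lattice
\[
\Lambda=\sum_i\beta^{a-1}A\cdot\exp(\beta N)\tau_i
\]
is contained in $\overline M\cap L_N$. It is obtained from $\bigoplus A\sigma_j$ by the matrix $\beta^{a-1}C$, whose determinant is a unit of $A$ times $u^{k-p(a-1)}$. The norm of $u$ from $K[v]/(v^a)$ to $K$ has valuation $a$. Since the $\sigma_j$ form a basis of $\overline M\cap L$ over $R[v]/(v^a)$, we get
\[
[\Lambda:\overline M\cap L]=-a\big(k-p(a-1)\big)-p\binom a2=p\binom a2-ak.\qedhere
\]
\end{proof}

\subsection{Choosing a nearby module}
Assume from now on that $a\geq32\kappa$. Fix $M$ of level $a$, let $d_i$ be the indices of $M^0$, and put $\lambda=\lfloor a/2\rfloor-2\kappa$. Call $d_i$ \emph{low} if $d_i\leq\lambda$, \emph{high} if $d_i\geq a-\lambda$, and \emph{middle} otherwise. Let $\nu$ be the number of middle indices.

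Let $T^-\subset T^+\subset M$ be given by the sum of the low summands of $M^0$, and by the sum of the low and middle summands. Let $S^-\subset S^+$ be their saturations in $U[v]$. For a torsion free subquotient $W$ of $U[v]$, put
\[
\delta(W)=\deg W^0-\deg W^N .
\]
This is additive in exact sequences, and $|\delta(W)|\leq\kappa\rk W$ by \eqref{eq:indices}. Also $\delta(T^-)=\delta(S^-)$, since $T^-$ and $S^-$ agree away from $v=0$.

\begin{lemma}\label{lem:round}
There is a saturated submodule $S$ with $S^-\subset S\subset S^+$ such that $M'=S+v^aU[v]$ satisfies
\[
(\iota_N-\iota_0)(M')\geq-a\,\delta(S)-\frac12\sum_{\mathrm{low}}d_i^2-\frac12\sum_{\mathrm{high}}(a-d_i)^2 .
\]
\end{lemma}

\begin{proof}
Define $S$ by taking $(S/S^-)^0$ to be the sum of the summands of $(S^+/S^-)^0$ of nonnegative degree. Put $Q=U[v]/S$ and $Q^+=U[v]/S^+$. Write $S^0=\bigoplus\OO(-e_i)$ and $Q^0=\bigoplus\OO(e_i')$, where all $e_i,e_i'\geq0$.

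For $j\geq0$, the bundle $(S/S^-)^0(j-1)$ has no $H^1$, and $(S^+/S)^0(-j-1)$ has no $H^0$. We also have inclusions $(T^-)^0\subset(S^-)^0$ and $(Q^+)^0(-a)\subset(M/T^+)^0$ of bundles of equal rank. Therefore
\begin{align*}
\sum_i(e_i-j)^+&=h^1(S^0(j-1))\leq h^1((T^-)^0(j-1))=\sum_{\mathrm{low}}(d_i-j)^+,\\
\sum_i(e_i'-j)^+&=h^0(Q^0(-j-1))\leq h^0((M/T^+)^0(a-j-1))=\sum_{\mathrm{high}}(a-d_i-j)^+ .
\end{align*}
Taking $j=\lambda$ shows $e_i,e_i'\leq\lambda$. Since $x^2=x+2\sum_{j\geq1}(x-j)^+$ for integers $x\geq0$, we also get
\begin{equation}\label{eq:squares}
\sum e_i^2+\sum e_i'^2\leq\sum_{\mathrm{low}}d_i^2+\sum_{\mathrm{high}}(a-d_i)^2 .
\end{equation}

The sequence $0\to S^0\to(M')^0\to Q^0(-a)\to0$ splits, because $e_i\leq\lambda<a-\lambda\leq a-e_l'$ for all $i,l$. So the indices of $(M')^0$ are the $e_i$ and the $a-e_i'$. With $p=\rk S$ we have $c(M')=pa$, and Lemma \ref{lem:untwisted} gives
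\[
\iota_0(M')=p\binom a2+a\deg S^0+\frac12\sum e_i^2+\frac12\sum e_i'^2 .
\]
Subtract this from the bound of Lemma \ref{lem:free}, and use \eqref{eq:squares}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:line}]
Write $c=c(M)$ and $\theta=q(S^-)+q^\vee(S^+)$, and let $S$ and $M'$ be as in Lemma \ref{lem:round}. For a bundle with indices $b_i$, put $h=\sum_i(a/2-b_i)^+$. This is the average of the values of $h^0$ on its twists by $\lfloor a/2\rfloor-1$ and $\lceil a/2\rceil-1$, so $h$ is subadditive in exact sequences.

\textbf{Step 1: a lower bound for $\iota_N(M)$.} Both $M$ and $M'$ lie in $S+M$, with codimensions $q(S)$ and $q^\vee(S)$. By \eqref{eq:qq} and the monotonicity of $q$ and $q^\vee$,
\[
q(S)\leq q(S^-)+a\rk(S/S^-),\qquad q^\vee(S)\leq q^\vee(S^+)+a\rk(S^+/S).
\]
So Lemma \ref{lem:lipschitz} gives
\[
(\iota_N-\iota_0)(M)\geq(\iota_N-\iota_0)(M')-\kappa(\theta+a\nu).
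\]
Lemma \ref{lem:untwisted} can be rewritten as
\[
\iota_0(M)+\frac c2=a\,h(M^0)+\frac12\sum_i\min\{d_i,a-d_i\}^2 .
\]
A middle index has $\min\{d_i,a-d_i\}\geq a/2-2\kappa$. Combining the last two displays with Lemma \ref{lem:round}, the terms from the low and high indices cancel, and
\begin{equation}\label{eq:step1}
\iota_N(M)+\frac c2\geq a\,h(M^0)-a\,\delta(S)+\frac\nu2\Big(\frac a2-2\kappa\Big)^2-\kappa(\theta+a\nu).
\end{equation}

\textbf{Step 2: an upper bound for $h(M^N)$.} By \eqref{eq:indices}, the indices of $(T^-)^N$ are at most $\lambda+\kappa<a/2$, and those of $(M/T^+)^N$ are at least $a-\lambda-\kappa>a/2$. Therefore
\[
h((T^-)^N)=h((T^-)^0)-\delta(S^-),\qquad h((M/T^+)^N)=0 .
\]
By \eqref{eq:indices} again, $h((T^+/T^-)^N)\leq h((T^+/T^-)^0)+\kappa\nu$. Finally, $\delta(S)\leq\delta(S^-)+\kappa\nu$ and $h(M^0)=h((T^-)^0)+h((T^+/T^-)^0)$. Subadditivity now gives
\begin{equation}\label{eq:step2}
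h(M^N)\leq h(M^0)-\delta(S)+2\kappa\nu .
\end{equation}

\textbf{Step 3: a lower bound for $\sum q_j$.} For $0\leq j<a$, let $\varepsilon_j$ be $1$, $\frac12$ or $0$ according as $j$ is less than, equal to or greater than $(a-1)/2$. Then $1-\varepsilon_j=\varepsilon_{a-1-j}$, and $\sum_{j\geq d}\varepsilon_j=(a/2-d)^+$ for integers $d\geq0$. In particular $\sum_j\varepsilon_jn_j=h(M^N)$. By \eqref{eq:qq},
\[
q_j=\varepsilon_jq(S_j)+(1-\varepsilon_j)\big(q^\vee(S_j)+an_j-c\big).
\]
Summing over $j$ and using $\sum n_j=c$, we find
\[
\sum_jq_j=\frac{ac}2-a\,h(M^N)+\sum_j\varepsilon_jq(S_j)+\sum_j(1-\varepsilon_j)q^\vee(S_j).
\]
The bounds on indices in Step 2 show that $S^-_K\subset S_j$ for $j\geq\lambda+\kappa$, and that $S_j\subset S^+_K$ for $j\leq a-1-\lambda-\kappa$. The first range has total weight $a/2-\lambda-\kappa\geq\kappa$ for the weights $\varepsilon_j$, and the second has the same total for the weights $1-\varepsilon_j$. Hence
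\begin{equation}\label{eq:step3}
\sum_jq_j\geq\frac{ac}2-a\,h(M^N)+\kappa\theta .
\end{equation}

Adding \eqref{eq:step1} and \eqref{eq:step3}, and then applying \eqref{eq:step2}, we obtain
\[
\iota_N(M)+\sum_jq_j-\frac{a-1}2\,c\ \geq\ \nu\left(\frac12\Big(\frac a2-2\kappa\Big)^2-3\kappa a\right)=\nu\left(\frac{a(a-32\kappa)}8+2\kappa^2\right)\geq0.\qedhere
\]
\end{proof}

\section{Restriction to hypersurfaces}

We return to the notation of Section \ref{sec:borel}. The remaining ingredient of Theorem \ref{thm:main} is a restriction theorem for multiple hyperplanes.

\begin{proposition}\label{prop:multiple}
Let $E$ be a Borel-fixed sheaf with $N^{\kappa+1}=0$, where $\kappa\geq1$. If $a\geq32\kappa$, then $x_n^a$ is good for $E$.
\end{proposition}

\begin{proof}
The form $x_n^a$ is a nonzerodivisor because $\cG$ is torsion free. Put $t=z_1$ and $v=z_n$, and let $H=\{x_n=0\}\subset\PP^n$. Let $\cA$ be the pushforward of $\cG/x_n^a\cG$ to $H$ under the projection that forgets $x_n$. It is filtered by the sheaves $\cG|_H(-j)$ for $0\leq j<a$, so its slope is $\mu-(a-1)/2$. By \eqref{eq:locfree}, it is locally free outside a subset of codimension $2$ in $H$. In particular, the torsion of $E/x_n^aE$ affects neither $\alpha_{n-1}$ nor $\alpha_{n-2}$.

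Let $F$ be the first step of the Harder--Narasimhan filtration of $E/x_n^aE$ modulo torsion. Regard $F$ as a sheaf on $H$, where it is saturated in $\cA$ modulo torsion, and let $c$ be its rank. It suffices to prove
\begin{equation}\label{eq:goal}
\deg F\leq c\Big(\mu-\frac{a-1}2\Big).
\end{equation}

\textbf{Step 1: subsheaves of $\cG$.} By uniqueness, $F$ is preserved by the translations in $z_1,\dots,z_{n-1}$. So on the chart $x_0\neq0$, its preimage in $U[z_1,\dots,z_{n-1},v]$ is a submodule stable under $\partial/\partial z_i$ for $i<n$. It therefore equals $M[z_1,\dots,z_{n-1}]$ for some $M\subset U[v]$ of level $a$, with $c(M)=c$.

Form $T_j\subset S_j\subset U_K[v]$ as in Section \ref{sec:line}. These do not depend on $w$. The operators $y_k/x_0$ preserve $M$ and commute with $N$, so they act on $M^N$, and they preserve $T_j$ and $S_j$. Let $\cG_j\subset\cG$ be the saturated subsheaf whose generic fiber is spanned by $S_j$. It is a submodule of rank $n_j$. Since $E$ is semistable,
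\begin{equation}\label{eq:semistable}
\deg\cG_j\leq n_j\mu .
\end{equation}

\textbf{Step 2: changing the frame.} Choose a general line $\ell\subset H$ (so $\ell=H$ if $n=2$) and a general $w\in\CC^\times$. Then $t$ is a coordinate on $\ell$. The sheaf $\cE=\cG|_\ell$ is a vector bundle, and $F|_\ell$ is a subbundle of $\cA|_\ell$ of degree $\deg F$. The generic fiber of $\cA|_\ell$ is $V$, its stalk at $t=0$ is $L$, and the generic fiber of $F|_\ell$ is $\overline M$.

For $\beta\in\CC$, let $\ell_\beta$ be the image of $\ell$ under $x_n\mapsto x_n+wx_0+\beta x_1$. This element of $B'$ identifies $\cE$ with $\cG|_{\ell_\beta}$, and in the frames given by $U$ the identification is $\exp(\beta N)$. As $\ell$, $w$ and $\beta$ vary, $\ell_\beta$ is a general line in $\PP^n$.

Where $x_1\neq0$, the lines $\ell_\beta$ sweep out a plane isomorphically, with $\beta=(x_n-wx_0)/x_1=(v-w)/t$. There $x_n^a$ becomes a monic polynomial of degree $a$ in $\beta$. It follows that
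\[
\Phi\colon\cE\otimes\CC[\beta]_{<a}\dashrightarrow\cA|_\ell,\qquad\sigma\longmapsto\exp(\beta N)\sigma\bmod v^a,
\]
is an isomorphism over $\ell\setminus\{t=0\}$, including at $t=\infty$. It carries the stalk at $t=0$ to $L_N$. Let $F^\flat\subset\cE\otimes\CC[\beta]_{<a}$ be the subbundle with generic fiber $\Phi^{-1}(\overline M)$. Comparing stalks at $t=0$ gives
\begin{equation}\label{eq:flat}
\deg F^\flat=\deg F+\iota_N(M).
\end{equation}

\textbf{Step 3: filtering by degree in $\beta$.} Let $\Sigma=\ell\times\PP^1$, with $\beta$ as coordinate on the second factor, and let $\pr\colon\Sigma\to\ell$ be the projection. Via $\sigma\mapsto\exp(\beta N)\sigma$, the restriction of $\pr^*\cE$ to the generic fiber of $\pr$ is $U[v]^N$. Let $\cT_j\subset\cS_j\subset\pr^*\cE$ be the subsheaves of local sections whose restrictions to the generic fiber lie in $T_j^N$ and $S_j^N$. The corresponding quotients of $\pr^*\cE$ have no closed associated points, so $\cT_j$ and $\cS_j$ are locally free.

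The sheaf $\cS_j$ is saturated. For general $\beta$, its restriction to $\ell\times\{\beta\}$ is identified with $\cG_j|_{\ell_\beta}$, because both are subbundles with the same generic fiber. The quotient $\cS_j/\cT_j$ is supported on the curve $wx_0+\beta x_1=0$ and has generic length $q_j$. This curve has intersection number $1$ with $\ell\times\{\beta\}$. The degree of $\cT_j$ on $\ell\times\{\beta\}$ is independent of $\beta$, so \eqref{eq:semistable} gives
\[
\deg\cT_j|_{\ell\times\{\infty\}}=\deg\cG_j-q_j\leq n_j\mu-q_j .
\]

Let $F^\flat_j\subset F^\flat$ consist of the sections of degree at most $j$ in $\beta$. Twisting by multiples of $\ell\times\{\infty\}$, the definition of $T_j$ gives
\[
F^\flat_j=\pr_*\cT_j(j),\qquad F^\flat_{j-1}=\pr_*\cT_j(j-1).
\]
Hence $F^\flat_j/F^\flat_{j-1}$ embeds in $\cT_j|_{\ell\times\{\infty\}}$. Both sheaves have rank $n_j$, so the degree of the first is at most $n_j\mu-q_j$. Summing over $0\leq j<a$ yields
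\[
\deg F^\flat\leq c\mu-\sum_jq_j .
\]
By \eqref{eq:flat} and Proposition \ref{prop:line},
\[
\deg F\leq c\mu-\sum_jq_j-\iota_N(M)\leq c\mu-\frac{a-1}2\,c,
\]
which is \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $s=s(n,\rho)$ and $a\geq64s$. By Proposition \ref{prop:nilpotent}, every Borel-fixed sheaf of dimension $n$ and multiplicity at most $\rho$ has $N^{2s}=0$. Proposition \ref{prop:multiple} with $\kappa=2s-1$ shows that no such sheaf is $a$-bad. By Proposition \ref{prop:reduction}, $E$ is not $a$-bad either, and Lemma \ref{lem:good}(1) finishes the proof.
\end{proof}

The examples showing that the order of growth is optimal are elementary transformations of trivial bundles.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $Y\subset\PP^n$ be a hyperplane and $W=H^0(\OO_Y(b))$, and define $G$ by
\[
0\longrightarrow G\longrightarrow W\otimes\OO_{\PP^n}\longrightarrow\OO_Y(b)\longrightarrow0 .
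\]
Then $G$ is a vector bundle of rank $\binom{b+n-1}{n-1}$ and degree $-1$, with $H^0(G)=0$.

Let $G'\subset G$ be a nonzero saturated subsheaf of smaller rank. It is a reflexive subsheaf of a trivial bundle, so $\deg G'\leq0$. If equality held, its Pl\"ucker coordinates would be constant and $G'$ would be trivial, contradicting $H^0(G)=0$. Thus $\mu(G')\leq-1/\rk G'<\mu(G)$, and $G$ is stable.

Now let $D=\{f=0\}$ be a general hypersurface of degree $b$. The sequence stays exact on $D$, so $G|_D$ is the kernel of $W\otimes\OO_D\to\OO_{Y\cap D}(b)$. The nonzero element $f|_Y\in W$ is a section of this kernel. Since $G|_D$ has negative degree, it is not semistable.
\end{proof}

\end{document}
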